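\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand\m{\mathfrak{m}}
\newcommand\ga{\mathfrak{a}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\Ann{\operatorname{Ann}}
\newcommand\codim{\operatorname{codim}}
\newcommand\df{\operatorname{def}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\OO{\mathcal{O}}
\newcommand\UU{\mathcal{U}}
\newcommand\LL{\mathcal{L}}
\newcommand\bX{\mathbf{X}}
\newcommand\bK{\mathbf{K}}

\begin{document}
\title[Sperner property and Lefschetz matrices]{Sperner property of complete intersections and of Gorenstein algebras of codimension three}
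\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, over an arbitrary field, every standard graded Artinian complete intersection and every standard graded Artinian Gorenstein algebra of codimension three has the Sperner property. More generally, both have the strong Sperner property. The results follow from a hard Lefschetz theorem in which the linear form is replaced by a square matrix of linear forms.
\end{abstract}
\maketitle

\section*{Introduction}
The Dilworth number of a graded Artinian algebra $A=\bigoplus_t A_t$ is the largest number of generators needed by an ideal of $A$. The algebra has the {\em Sperner property} if this number equals $\max_t\dim A_t$. These notions were introduced by Watanabe \cite{Wa} as ring-theoretic counterparts of the width of a poset and of Sperner's theorem. For rings, as for posets \cite{S2}, the usual proof of the Sperner property goes through a Lefschetz element. Maeno and Numata \cite{MN} gave such a proof for modular geometric lattices. They took the lattice as a basis of a Gorenstein algebra, and used Poincar\'e duality to show that multiplication by a linear form has full rank.

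In the present paper we apply this scheme to the two classes of Gorenstein algebras for which the Lefschetz property has been studied most: complete intersections, and algebras of codimension three (see \cite{HMMNWW}). In positive characteristic Lefschetz elements need not exist in either class. The Sperner property, on the other hand, may be expected in every characteristic. For complete intersections this problem is posed by Harima, Wachi and Watanabe \cite{HWW}.

In characteristic zero, Lefschetz elements give the Sperner property of monomial complete intersections \cite{S2}, \cite{Wa}, and of complete intersections of codimension three \cite{HMNW}. It is shown in \cite{HWW} that the Eisenbud--Green--Harris conjecture implies the Sperner property of complete intersections. By \cite{Ab}, this covers those generated by products of linear forms. For Gorenstein algebras of codimension three, the Hilbert function is unimodal by Stanley's theorem \cite{S1}, and partial results on the weak Lefschetz property are found in \cite{BMMNZ} and \cite{Ja}. To our knowledge, their Sperner property was not known in any characteristic.

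Our starting point is that the passage from Lefschetz to Sperner still works when the linear form is replaced by an $N\times N$ matrix $\Lambda$ of linear forms acting on $A^N$. If $A$ has socle degree $e$, we call $\Lambda$ a {\em strong Lefschetz matrix} when all the maps
\[ \Lambda^{e-2i}:A_i^N\longrightarrow A_{e-i}^N \]
are bijective. We will show that, over any field, such a matrix exists for every complete intersection (Theorem \ref{ci}) and for every Gorenstein algebra of codimension at most three (Theorem \ref{three}). All these algebras therefore have the Sperner property, and even the strong Sperner property. The bound on the codimension is sharp (Example \ref{ikeda}). We make no claim about the case $N=1$.

Matrices have the advantage that the implication can be reversed. By the theory of noncommutative rank \cite{FR}, \cite{IQS}, a strong Lefschetz matrix exists exactly when $A$ satisfies a linear form of Hall's marriage condition. For complete intersections we reduce to the monomial case by the matrix roots of forms due to Backelin and Herzog \cite{BH}, \cite{HUB}. In codimension three we study a largest violation of Hall's condition. Poincar\'e duality forces it to be a large space of ternary forms with slow growth, and a vector bundle on $\PP^2$ shows that most of these forms have a common factor.

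We recall, although we have not checked the text and do not use it, that a proof of the Eisenbud--Green--Harris conjecture in characteristic zero was announced by OpenAI in 2026, based on commuting linear forms with coefficients in a division algebra. By \cite{HWW}, it would give the Sperner property of complete intersections in characteristic zero, and the use of commuting forms in that setting should be credited there. It would not cover positive characteristic, nor Theorem \ref{three}.

\section{Gorenstein algebras and Lefschetz matrices}
In this section we fix the notation and derive the Sperner property from a Lefschetz matrix. Throughout, $A=\bigoplus_{t=0}^eA_t$, $A_e\neq0$, is a finite-dimensional commutative graded algebra over a field $k=A_0$, generated by $A_1$. We put $h_t=\dim A_t$ and $\m=\bigoplus_{t>0}A_t$. The number $h_1$ is the {\em codimension} of $A$.

The following is standard (see \cite{HMMNWW}).
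\begin{prop}\label{duality}
The algebra $A$ is Gorenstein if and only if $h_e=1$ and the pairings $A_t\times A_{e-t}\to A_e$ are perfect. In this case, for a nonzero $g\in A_a$, the algebra $A/(0:g)\cong gA(a)$ is Gorenstein of socle degree $e-a$.
\end{prop}
For a subspace $X\subset A_t$ of a Gorenstein algebra, $X^\perp\subset A_{e-t}$ denotes its orthogonal complement.

\begin{dfn}
A matrix $\Lambda\in\Mat_N(A_1)$, $N\geq1$, is a {\em strong Lefschetz matrix} of $A$ if $\Lambda^{e-2i}:A_i^N\to A_{e-i}^N$ is bijective for $0\leq i\leq e/2$.
\end{dfn}
Equivalently, $A^N$ is a direct sum of cyclic graded $k[\Lambda]$-modules, each of which occupies an interval of degrees of the form $[i,e-i]$. In particular, $(h_t)$ is then symmetric and unimodal.

\begin{dfn}
We say that $A$ has the {\em strong Sperner property} if, for every $r\geq1$, the maximum of $\dim\ga/\m^r\ga$ over all ideals $\ga\subset A$ is the sum of the $r$ largest values $h_t$. The case $r=1$ is the Sperner property.
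\end{dfn}

\begin{prop}\label{sperner}
If $A$ has a strong Lefschetz matrix, then it has the strong Sperner property.
\end{prop}
\begin{proof}
We may assume $r\leq e+1$. For any ideal $\ga$ we have $\Lambda^r\ga^N\subset(\m^r\ga)^N$. Hence
\[ N\dim\ga/\m^r\ga\leq\dim\ga^N/\Lambda^r\ga^N=\dim\ker(\Lambda^r|_{\ga^N})\leq\dim\ker(\Lambda^r|_{A^N}). \]
Put $s=\lfloor(e+1-r)/2\rfloor$. Each interval $[i,e-i]$ either contains $[s,s+r-1]$ or is contained in it. So the last dimension is $N(h_s+\cdots+h_{s+r-1})$. This is $N$ times the sum of the $r$ largest values, and the bound is attained by $\ga=\m^s$.
\end{proof}

\begin{rem}\label{general}
(1) Suppose that $A\otimes\bar k$ has a strong Lefschetz matrix of size $N$. It is defined over a finite extension $K/k$. The regular representation $K\to\Mat_{[K:k]}(k)$ turns it into a strong Lefschetz matrix of $A$ of size $N[K:k]$. So in proving existence we may assume that $k$ is algebraically closed.

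(2) Let $k$ be infinite. The bijectivity of $\Lambda^{e-2i}$ is a Zariski open condition on $\Lambda$, and it is preserved by block-diagonal sums. Hence finitely many such conditions, each satisfied by some matrix, are satisfied simultaneously by a general matrix of a suitable size. In particular, finitely many quotients of a polynomial ring that have strong Lefschetz matrices have a common one.
\end{rem}

\section{Hall condition}
In this section $k$ is algebraically closed and $h_t=h_{e-t}$ for all $t$. We translate the existence of a strong Lefschetz matrix into inequalities for subspaces.

\begin{dfn}
Let $0\leq i<e/2$ and $j=e-i$. An {\em $i$-family} is a sequence $\bX=(X_i,\ldots,X_{j-1})$ of subspaces $X_t\subset A_t$. We put $X_j=0$ and define
\[ \partial_t\bX:=X_t+A_1X_{t-1}\quad(i<t\leq j),\qquad
\df\bX:=\sum_{t=i}^{j-1}\dim X_t-\sum_{t=i+1}^{j}\dim\partial_t\bX. \]
We say that $A$ satisfies the {\em Hall condition} $(H_i)$ if $\df\bX\leq0$ for every $i$-family $\bX$.
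\end{dfn}
For $j=i+1$, this is the matching condition of \cite{HWW} in degree $i$. We use the following theorem on noncommutative rank.

\begin{prop}\label{ncrank} {\rm (\cite{FR}, \cite[Theorem 1.5]{IQS})}
Let $V,W$ be vector spaces of the same finite dimension, and let $\mathcal B$ be a linear space of maps $V\to W$. If $\dim\mathcal BX\geq\dim X$ for every subspace $X\subset V$, then $\Mat_N(k)\otimes\mathcal B$ contains an isomorphism $V^N\to W^N$ for some $N\geq1$.
\end{prop}

\begin{prop}\label{hall}
The algebra $A$ has a strong Lefschetz matrix if and only if it satisfies $(H_i)$ for all $0\leq i<e/2$.
\end{prop}
\begin{proof}
Fix $i$. Put $d=j-i$, $V=\bigoplus_{t=i}^{j-1}A_t$ and $W=\bigoplus_{t=i+1}^{j}A_t$, so that $\dim V=\dim W$.

Let $\Lambda$ be a strong Lefschetz matrix. The map $V^N\to W^N$ given by $(v_t)\mapsto(\Lambda v_{t-1}-v_t)$, with $v_j=0$, is injective, since its kernel is isomorphic to that of $\Lambda^d$ on $A_i^N$. It sends $\bigoplus X_t^N$ into $\bigoplus(\partial_t\bX)^N$. This gives $(H_i)$.

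Conversely, assume $(H_i)$. Let $\pi_t:V\to A_t$ be the projections. Let $\mathcal B$ be spanned by the maps $x\pi_t$ for $x\in A_1$, $i\leq t<j$, and the maps $\pi_t$ for $i<t<j$. For $X\subset V$ and $\bX=(\pi_tX)_t$ we have $\mathcal BX=\bigoplus\partial_t\bX$ and $\dim X\leq\sum\dim\pi_tX$. So Proposition \ref{ncrank} gives an isomorphism of the form
\[ (v_t)\mapsto(\Lambda_tv_{t-1}-P_tv_t),\qquad \Lambda_t\in\Mat_N(A_1),\quad P_t\in\Mat_N(k). \]
By openness we may take the $P_t$ invertible. Then
\[ \Lambda_jP_{j-1}^{-1}\Lambda_{j-1}\cdots P_{i+1}^{-1}\Lambda_{i+1}:A_i^N\to A_j^N \]
is injective, hence bijective. Therefore the product of $d$ general matrices in $\Mat_N(A_1)$ is bijective on $A_i^N$, in whichever order they are taken. Use them as the nonzero blocks of a cyclic block matrix $\Lambda$ of size $dN$. Then $\Lambda^d$ is block-diagonal, and its blocks are such products. So $\Lambda^d:A_i^{dN}\to A_j^{dN}$ is bijective. By Remark \ref{general} (2), one matrix works for all $i$.
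\end{proof}

\begin{lem}\label{monomial}
The algebra $B=k[y_1,\ldots,y_n]/(y_1^{d_1},\ldots,y_n^{d_n})$ has a strong Lefschetz matrix in every characteristic.
\end{lem}
\begin{proof}
We check $(H_i)$. Replacing each $X_t$ by its initial space for a monomial order does not decrease $\df\bX$. So we may assume that the $X_t$ are spanned by monomials.

By \cite{BTK}, the monomials of $B$, ordered by divisibility, have a partition into symmetric saturated chains. The chains meeting degree $i$ reach degree $j$. For a monomial $u$ with $i\leq\deg u<j$, let $\psi(u)$ be the successor of $u$ if $u$ lies on one of these chains, and let $\psi(u)=u$ otherwise. Then $\psi$ is injective, and it sends the monomials of $\bigoplus X_t$ into $\bigoplus\partial_t\bX$.
\end{proof}

\section{Complete intersections}
In this section we show that a suitable number of copies of any complete intersection forms a free module over a monomial one. The next lemma is due to Backelin and Herzog \cite{BH} (see also \cite{HUB}). We include the proof to show that the characteristic plays no role.

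\begin{lem}\label{root}
Let $k$ be algebraically closed, and let $f\in S=k[x_1,\ldots,x_n]$ be a form of degree $d\geq1$. Then $\Theta^d=f\cdot1$ for some square matrix $\Theta$ with entries in $S_1$.
\end{lem}
\begin{proof}
Let $\zeta\in k$ be a root of the $d$-th cyclotomic polynomial. In $\ZZ[q]$ this polynomial divides $q^d-1$ and the $q$-binomial coefficients $\binom{d}{r}_q$ for $0<r<d$. Hence $\zeta^d=1$, and $\beta\alpha=\zeta\alpha\beta$ implies $(\alpha+\beta)^d=\alpha^d+\beta^d$.

We use induction on the number of terms of $f$, starting from $f=0$. Write $f=g+f'$, where $g=\prod_{r\in\ZZ/d}l_r$ is a product of linear forms, and suppose that $\Theta'^{\,d}=f'\cdot1$. On the free $S$-module with basis $(\varepsilon_r)_{r\in\ZZ/d}$, define $\Gamma\varepsilon_r=l_r\varepsilon_{r+1}$ and $Z\varepsilon_r=\zeta^r\varepsilon_r$. Then $\Gamma^d=g\cdot1$, $Z^d=1$ and $Z\Gamma=\zeta\Gamma Z$. So $\Theta=\Gamma\otimes1+Z\otimes\Theta'$ satisfies $\Theta^d=(g+f')\cdot1$.
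\end{proof}

\begin{prop}\label{free}
Let $k$ be algebraically closed. Let $A=S/(f_1,\ldots,f_n)$ be a complete intersection with $\deg f_\nu=d_\nu$, and let $B$ be as in Lemma \ref{monomial}. For some $N$, there is an action of $B$ on $A^N$ in which each $y_\nu$ acts by a matrix in $\Mat_N(A_1)$, and for which $A^N\cong B^N$ as graded $B$-modules.
\end{prop}
\begin{proof}
Take matrices $\Theta_\nu$ with $\Theta_\nu^{d_\nu}=f_\nu\cdot1$, and put $\Lambda_\nu=1\otimes\cdots\otimes\Theta_\nu\otimes\cdots\otimes1$. These are pairwise commuting matrices of linear forms of one size $N$. Letting $y_\nu$ act by $\Lambda_\nu$ makes $U=S^N$ a graded module over $k[y]=k[y_1,\ldots,y_n]$.

The element $y_\nu^{d_\nu}$ acts on $U$ as $f_\nu$. So $y_1^{d_1},\ldots,y_n^{d_n}$ is a regular sequence on $U$, with finite-dimensional quotient $A^N$. It follows that $U$ is a finitely generated $k[y]$-module of depth $n$, and hence it is free. Its Hilbert series is $N/(1-z)^n$, so a basis consists of $N$ elements of degree zero. Reducing $U\cong k[y]^N$ modulo the $y_\nu^{d_\nu}$ gives $A^N\cong B^N$.
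\end{proof}

\begin{thm}\label{ci}
Every standard graded Artinian complete intersection over a field has a strong Lefschetz matrix. In particular, it has the strong Sperner property.
\end{thm}
\begin{proof}
We may assume that $k$ is algebraically closed. By Lemma \ref{monomial}, $B$ has a strong Lefschetz matrix of some size $M$. In its entries, replace each $y_\nu$ by the matrix given by Proposition \ref{free}. The result lies in $\Mat_{MN}(A_1)$, and it acts on $A^{MN}\cong(B^M)^N$ as $N$ copies of the original matrix. The last claim follows from Proposition \ref{sperner}.
\end{proof}

\begin{cor}
Let $\ga$ be a graded ideal of a complete intersection $A$. Then the Hilbert function of $\ga$ is an average of Hilbert functions of monomial ideals of $B$.
\end{cor}
\begin{proof}
After extending $k$, the space $\ga^N$ is a graded $B$-submodule of $A^N\cong B^N$. Its initial submodule has the same Hilbert function and is a direct sum of $N$ monomial ideals.
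\end{proof}

\begin{ex}
In characteristic $p>0$, every linear form $\ell$ in the algebra $k[x,y,z]/(x^p,y^p,z^p)$ satisfies $\ell^p=0$, while $e=3p-3\geq p$. So there is no strong Lefschetz element. Thus one cannot take $N=1$ in Theorem \ref{ci}, nor in Theorem \ref{three} below.
\end{ex}

\section{Gorenstein algebras of codimension three}
In this section $S=k[x,y,z]$. We begin with a lemma on large spaces of forms that grow slowly. Common factors are known to appear when the growth is the least allowed by Macaulay's theorem \cite{BGM}. Here the growth need not be the least possible, and we find a factor common to most of the forms.

\begin{lem}\label{factor}
Let $k$ be algebraically closed. Let $V\subset S_i$ and $W\subset S_{i+1}$ be subspaces such that
\[ S_1V\subset W,\qquad \sigma:=\dim W-\dim V\leq i+1,\qquad 2\dim V>\dim S_i. \]
Then there are subspaces $V\subset V'\subset S_i$ and $W\subset W'\subset S_{i+1}$, and a nonzero form $f$ of degree $a$ with $1\leq a\leq i$, such that:

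$(1)$ $S_1V'\subset W'$ and $\dim W'-\dim V'\leq\sigma;$

$(2)$ $fS_{i-a}\subset V';$

$(3)$ $2\dim(V'/fS_{i-a})\leq H(i)-H(i-a)$, where $H(t)=\dim(S/fS)_t$.
\end{lem}

\begin{proof}
Let $F$ be the graded free $S$-module generated by a basis of $V$ in degree $i$, and by a basis of a complement of $S_1V$ in $W$ in degree $i+1$. Let $R\subset F_{i+1}$ be the kernel of $F_{i+1}\to W$, and put $M=F/SR$. The natural map $M\to S$ identifies $M_i$ with $V$ and $M_{i+1}$ with $W$.

The sheaf $\UU_0=\widetilde M(i+1)$ on $\PP^2$ has a presentation
\[ R\otimes\OO\to\widetilde F(i+1)\to\UU_0\to0, \]
where $\widetilde F(i+1)$ is a sum of copies of $\OO(1)$ and $\OO$. Its double dual $\UU$ is a vector bundle. The map $\UU_0\to\OO(i+1)$ factors through a map $\varphi:\UU\to\OO(i+1)$.

Let $L=\{\ell=0\}$ be a general line. The map $\UU_0\to\UU$ has torsion kernel, and its cokernel has finite support. So $\UU_0|_L\to\UU|_L$ is surjective, and its kernel has finite support. In particular $\UU|_L$ is globally generated, and we can write
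\[ \UU|_L\cong\bigoplus_\nu\OO_L(v_\nu-1),\qquad v_1\geq v_2\geq\cdots\geq1. \]
We put $v_2=0$ if the rank is one. The image of $R\otimes\OO_L$ in $\widetilde F(i+1)|_L$ has vanishing $H^1$. Hence $(M/\ell M)_{i+1}=W/\ell V$ maps onto $H^0(\UU_0|_L)$, and so onto $H^0(\UU|_L)$. This shows
\[ \sum_\nu v_\nu\leq\sigma. \]

Define a graded ideal $\ga\subset S$ by $\ga_t=\varphi\big(H^0(\UU(t-i-1))\big)$. Put $V'=\ga_i$ and $W'=\ga_{i+1}$. These contain $V$ and $W$. For $q\geq0$, the space $\ga_{i+1-q}/\ell\ga_{i-q}$ is a quotient of
\[ H^0(\UU(-q))/\ell H^0(\UU(-q-1))\subset H^0(\UU|_L(-q)). \]
Therefore
\begin{equation}\label{growth}
\dim\ga_{i+1-q}-\dim\ga_{i-q}\leq\sum_\nu\max(v_\nu-q,0).
\end{equation}
The case $q=0$ gives (1).

Let $f$ be a nonzero element of $\ga$ of the least degree $a$. Since $V\neq0$, we have $a\leq i$, and (2) holds. Put $u=i+2-a$. The case $q=u-1$ of \eqref{growth} gives $u\leq v_1\leq i+1$, so $a\geq1$. Note also that
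\begin{equation}\label{large}
\dim V'>\tfrac12\dim S_i>\sigma^2/4.
\end{equation}

We claim that $u=v_1$. If $u\leq v_2$, then summing \eqref{growth} over $1\leq q\leq u-1$ gives
\[ \dim V'\leq\sum_{q=1}^{u-1}(\sigma-2q)=(u-1)(\sigma-u)\leq\sigma^2/4, \]
contrary to \eqref{large}. So $u>v_2$. The form $f$ comes from a nonzero map $\OO(u-1)\to\UU$. The saturation $\LL$ of its image is a line bundle $\OO(m)$ with $m\geq u-1\geq v_2$. On a general line, $\LL|_L$ is a subbundle of $\UU|_L$, and it has no nonzero map to $\OO_L(v_\nu-1)$ for $\nu\geq2$. Hence $m=v_1-1$. Since $\varphi$ does not vanish on $\LL$, we have $\ga_{i+1-m}\neq0$. Thus $m\leq u-1$, and the claim follows.

Summing \eqref{growth} over all $q\geq1$ gives
\[ \dim V'\leq\sum_\nu\binom{v_\nu}{2}\leq\frac{\sigma(u-1)}{2}. \]
Put $v=\sigma-u$. By \eqref{large} we have $u>v$, and also $a=i+2-u>v$. Since $\dim fS_{i-a}=\binom u2$, we obtain
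\[ \dim(V'/fS_{i-a})\leq\sum_{\nu\geq2}\binom{v_\nu}2\leq\binom v2. \]
Finally, for $i-a<t\leq i$ we have $H(t)-H(t-1)=\min(t+1,a)\geq\min(u,a)>v$. Hence $H(i)-H(i-a)\geq av\geq2\binom v2$, which proves (3).
\end{proof}

In the next proof, the lattice of extremal families and its duality are modelled on the Dilworth lattice of Ikeda and Watanabe \cite{IW}. Induction on the socle degree through the algebras $A/(0:g)$ was used for Hilbert functions in \cite{Za} and \cite{MNZ}.

\begin{thm}\label{three}
Every standard graded Artinian Gorenstein algebra of codimension at most three over a field has a strong Lefschetz matrix. In particular, it has the strong Sperner property.
\end{thm}

\begin{proof}
We may assume that $k$ is algebraically closed and that $A$ is a quotient of $S$. We use induction on $e$, the case $e=0$ being trivial. By Proposition \ref{hall}, it is enough to prove $(H_i)$ for $0\leq i<e/2$, and we do this by descending induction on $i$. Put $j=e-i$, and suppose that the maximum $\delta$ of $\df\bX$ over all $i$-families is positive.
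\medskip

\noindent Step 1: {\em If $j\geq i+2$, then $\dim A_1Y\geq\dim Y$ for every subspace $Y\subset A_i$.}

For each variable $\xi\in\{x,y,z\}$ that is nonzero in $A$, the algebra $A/(0:\xi)$ is Gorenstein of socle degree $e-1>2i$. By induction and Remark \ref{general} (2), these algebras have a common strong Lefschetz matrix $\Lambda\in\Mat_N(S_1)$. It is injective on each $(\xi A_i)^N$. So if $w\in A_i^N$ and $\Lambda w=0$, then $xw=yw=zw=0$. As $i<e$, this gives $w=0$. Hence $\Lambda$ embeds $Y^N$ into $(A_1Y)^N$.
\medskip

\noindent Step 2: {\em The largest extremal family.}

We have $\partial_t(\bX+\bX')=\partial_t\bX+\partial_t\bX'$ and $\partial_t(\bX\cap\bX')\subset\partial_t\bX\cap\partial_t\bX'$. Hence
\[ \df(\bX+\bX')+\df(\bX\cap\bX')\geq\df\bX+\df\bX'. \]
So the $i$-families with $\df=\delta$ are closed under sums, and one of them, $\bK=(K_i,\ldots,K_{j-1})$, contains all the others. Put
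\[ J_t=\partial_t\bK,\qquad c=\sum_{i<t<j}\dim J_t/K_t,\qquad \kappa=h_i-\dim K_i,\qquad X=J_j^\perp\subset A_i. \]
Since $\delta=\dim K_i-\dim J_j-c$ and $h_i=h_j$, we have
\begin{equation}\label{dimX}
\dim X=\kappa+c+\delta.
\end{equation}

Consider the dual family $\bK^*=(J_{e-t}^\perp)_{i\leq t<j}$. The inclusions $K_t\subset J_t$ and $A_1K_{t-1}\subset J_t$ give $\partial_t\bK^*\subset K_{e-t}^\perp$ for $i<t\leq j$. Therefore
\[ \df\bK^*\geq\sum_{t=i+1}^j(h_t-\dim J_t)-\sum_{t=i}^{j-1}(h_t-\dim K_t)=\delta. \]
It follows that $\bK^*\subset\bK$. In particular,
\begin{equation}\label{inside}
X\subset K_i.
\end{equation}

\noindent Step 3: {\em We have $h_{i+1}-\dim J_{i+1}\geq\kappa+\delta$.}

If $j=i+1$, this is \eqref{dimX}. Let $j\geq i+2$. Then
\[ \sum_{t=i+1}^{j-2}\dim K_t\leq\sum_{t=i+2}^{j-1}\dim J_t. \]
Indeed, both sums are empty if $j=i+2$, and otherwise this follows from $(H_{i+1})$ applied to $(K_{i+1},\ldots,K_{j-2})$. Hence
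\[ \delta\leq(\dim K_i-\dim J_{i+1})+(\dim K_{j-1}-\dim J_j). \]
Since $A_1X\subset K_{j-1}^\perp$, Step 1 gives $h_j-\dim J_j\leq h_{j-1}-\dim K_{j-1}$. So the second bracket is at most $h_{j-1}-h_j=h_{i+1}-h_i$, and the claim follows.
\medskip

\noindent Step 4: {\em The common factor.}

Let $V\subset S_i$ and $W\subset S_{i+1}$ be the preimages of $K_i$ and $J_{i+1}$. Then $S_1V\subset W$. By Step 3,
\[ \dim W-\dim V\leq\dim S_{i+1}-\dim S_i-\delta\leq i+1. \]
By \eqref{dimX} and \eqref{inside}, we have $\dim V\geq\dim X>\kappa=\dim S_i-\dim V$. So Lemma \ref{factor} applies and gives $V'$, $W'$, $f$ and $a$.

Replace $K_i$ in $\bK$ by the image of $V'$. The new $\partial_{i+1}$ lies in the image of $W'$, and the other $\partial_t$ are unchanged. So the new family has
\[ \df\geq\delta+\dim V'/V-\dim W'/W\geq\delta. \]
By the maximality of $\bK$, we get $V'=V$. Put $p=\dim(V/fS_{i-a})$. We now have
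\begin{equation}\label{data}
\begin{gathered}
(fA)_i\subset K_i,\qquad \dim K_i/(fA)_i\leq p,\\
\kappa=H(i)-p,\qquad 2p\leq H(i)-H(i-a).
\end{gathered}
\end{equation}

\noindent Step 5: {\em We have $\dim X\leq p+H(i-a)+c$.}

By \eqref{inside} and \eqref{data}, the space $X'=X\cap(fA)_i$ has codimension at most $p$ in $X$. We bound the kernel and the image of multiplication by $f$ on $X'$.

If $f^2=0$ in $A$, the image is zero, and $\dim X'\leq\dim(fA)_i\leq H(i-a)$. So assume $f^2\neq0$, and let $A'=A/(0:f^2)$. This algebra is Gorenstein of socle degree $e-2a<e$, and $0\leq i-a<(e-2a)/2$. By induction, its Hilbert function is unimodal and it satisfies $(H_{i-a})$. In particular,
\[ \dim(f^2A)_i=\dim A'_{i-2a}\leq\dim A'_{i-a}=\dim(f^2A)_{i+a}. \]
So the kernel of $f$ on $(fA)_i$ has dimension
\[ \dim(fA)_i-\dim(f^2A)_{i+a}\leq\dim(fA/f^2A)_i\leq H(i-a). \]
The last inequality holds because $fA/f^2A$ is a quotient of $(S/fS)(-a)$.

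It remains to show that $\dim fX'\leq c$. For a subspace $Y\subset A_t$, let $Y^\flat\subset A'_{t-a}$ be the image of $\{g\in A_{t-a}\mid fg\in Y\}$. We have $A'_1Y^\flat\subset(A_1Y)^\flat$. If $Y_1\subset Y_2$, then $Y_1^\flat\subset Y_2^\flat$ and $\dim Y_2^\flat/Y_1^\flat\leq\dim Y_2/Y_1$.

Thus $(K_i^\flat,\ldots,K_{j-1}^\flat)$ is an $(i-a)$-family of $A'$ whose $\partial_{t-a}$ is contained in $J_t^\flat$. By \eqref{data}, $K_i^\flat=A'_{i-a}$. The condition $(H_{i-a})$ for $A'$ now gives
\[ \dim A'_{i-a}\leq\dim J_j^\flat+\sum_{i<t<j}\dim J_t^\flat/K_t^\flat\leq\dim J_j^\flat+c. \]
So $J_j^\flat$ has codimension at most $c$ in $A'_{j-a}$.

If $fg\in X$ and $fg'\in J_j$, then $f^2gg'=0$, that is, $gg'=0$ in $A'$. Hence $X^\flat$ is orthogonal to $J_j^\flat$ in $A'$, and Poincar\'e duality for $A'$ gives $\dim X^\flat\leq c$. Multiplication by $f^2$ identifies $X^\flat$ with $fX'$. This completes Step 5.
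\medskip

Combining Step 5 with \eqref{dimX} and \eqref{data}, we obtain
\[ \delta\leq p+H(i-a)-\kappa=2p-\big(H(i)-H(i-a)\big)\leq0. \]
This contradiction proves $(H_i)$. The last claim follows from Proposition \ref{sperner}.
\end{proof}

\section{Tensor products, posets and Hessians}
In this section we draw some further consequences, and show that Theorem \ref{three} does not extend to codimension four.

\begin{prop}
If $A$ and $A'$ have strong Lefschetz matrices, then so does $A\otimes A'$.
\end{prop}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $\Lambda,\Lambda'$ be the given matrices, of sizes $N,N'$, and let $e,e'$ be the socle degrees. Let $y_1$ and $y_2$ act on $A^N\otimes A'^{\,N'}$ by $\Lambda\otimes1$ and $1\otimes\Lambda'$. The resulting module is a direct sum of shifted algebras $k[y_1,y_2]/(y_1^{d_1},y_2^{d_2})$, each symmetric about the degree $(e+e')/2$. By Lemma \ref{monomial} and Remark \ref{general} (2), these algebras have a common strong Lefschetz matrix. Substitute $\Lambda\otimes1$ and $1\otimes\Lambda'$ into it.
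\end{proof}

\begin{cor}\label{class}
A tensor product of complete intersections and of Gorenstein algebras of codimension three has a strong Lefschetz matrix, and hence the strong Sperner property.
\end{cor}

Choose any basis $P_t$ of each $A_t$. Say that $v\in P_{t+1}$ covers $u\in P_t$ if $v$ occurs in the expansion of $\ell u$ for some $\ell\in A_1$. This defines a ranked poset $P=\bigcup_tP_t$. In \cite{MN}, the lattice of flats arises in this way.

\begin{cor}
Let $A$ be as in Corollary \ref{class}. For every choice of the bases $P_t$, the poset $P$ is rank-symmetric, rank-unimodal and strongly Sperner.
\end{cor}
\begin{proof}
Neither $P$ nor the hypothesis changes when $k$ is extended, so we may use Proposition \ref{hall}. Apply $(H_i)$ to families spanned by basis elements. By Hall's marriage theorem, there is a bijection
\[ \psi:P_i\cup\cdots\cup P_{j-1}\to P_{i+1}\cup\cdots\cup P_j \]
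such that $\psi(u)$ equals $u$ or covers $u$. Iterating $\psi$ from $P_i$ gives $h_i$ disjoint saturated chains from $P_i$ to $P_{e-i}$. For a rank-symmetric and rank-unimodal poset, the existence of such chains for all $i<e/2$ is equivalent to the strong Sperner property \cite[Lemma 1.1]{S2}.
\end{proof}

In characteristic zero, write $A=k[\partial/\partial x_1,\ldots,\partial/\partial x_n]/\Ann F$. The criterion for Lefschetz elements used in \cite{MN} is the nonvanishing of the higher Hessians $\det(\alpha_\mu\alpha_\nu F)$, where $(\alpha_\mu)$ is a basis of $A_i$. The classical way to make one of them vanish is to arrange a zero block of size $r\times s$ with $r+s>h_i$ (see \cite{Go}). The next corollary shows that this never happens for a ternary form $F$, nor when $A$ is a complete intersection.

\begin{cor}
Let $A$ be as in Corollary \ref{class}, and let $i\leq e/2$. If $X,Y\subset A_i$ are subspaces with $XY=0$, then $\dim X+\dim Y\leq h_i$.
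\end{cor}
\begin{proof}
The injective map $\Lambda^{e-2i}$ sends $X^N$ into $(Y^\perp)^N$.
\end{proof}

\begin{ex}\label{ikeda}
The following example is due to Ikeda \cite{Ik}. Let $k[x,y,u,v]$ act by contraction on
\[ F=xu^3v+yuv^3+x^2y^3, \]
and let $A$ be the quotient by $\Ann F$. This is a Gorenstein algebra of codimension four with Hilbert function $(1,4,10,10,4,1)$. Let $X\subset A_2$ be spanned by $xu,xv,yu,yv$. These monomials send $F$ to $u^2v,u^3,v^3,uv^2$. Hence $\dim X=4$ and $\dim A_1X=3$. The ideal $XA+\m^3$ needs $4+(10-3)=11$ generators. So $A$ does not have the Sperner property, and it has no strong Lefschetz matrix.
\end{ex}

\end{document}
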